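\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\begin{document}

\title[Irreducibility of random polynomials]{Irreducibility of random polynomials:\\ coefficients of arbitrary size}
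\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\CN$ be any finite set of at least two integers. We prove that a random monic polynomial of degree $n$ with coefficients in $\CN$ and non-zero constant term is irreducible with probability $1-O(n^{-1/2})$. The implied constant is absolute, so the elements of $\CN$ may be arbitrarily large in terms of $n$.

More generally, let the coefficients be drawn independently from a probability measure on $\Z$ whose atoms have mass at most $1-\eps$. If $n\ge e^{C/\eps}$, then with probability at least $1-\exp(-n^c)$ the polynomial has at most one irreducible factor other than the variable and the cyclotomic polynomials. Here $c,C>0$ are absolute, and nothing is assumed about the support or the moments of the measure. The proofs are unconditional.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Main results and plan of the proof}

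\section{Introduction}

Does a random polynomial of large degree stay irreducible when its coefficients are allowed to be enormous? For a finite set $\CN\subset\Z$, write $\Upsilon_\CN(n)$ for the set of polynomials
\[
A(T)=T^n+a_{n-1}T^{n-1}+\cdots+a_0
\]
with all $a_j\in\CN$ and $a_0\ne0$. If $n$ is fixed and $\CN$ is a long interval about the origin, almost all of them are irreducible; see van der Waerden \cite{vdW}. Odlyzko and Poonen \cite{OP} conjectured the same for $\CN=\{0,1\}$ and $n\to\infty$, and Konyagin \cite{Kon} excluded factors of degree up to a constant times $n/\log n$ in that model. Bary-Soroker and Kozma \cite{BK} proved irreducibility with high probability when $\CN=\{1,\dots,N\}$ and $N$ has four distinct prime factors. Breuillard and Varj\'u \cite{BV} treated general laws under the Riemann Hypothesis for Dedekind zeta functions.

Our starting point is the main theorem of Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK}. It concerns sets of $N$ consecutive integers in $[-H,H]$ and degrees $n\ge\max\{n_0,(\log H)^3\}$. It gives irreducibility with probability $\ge1-n^{-c}$ when $N\ge35$, and with probability bounded away from zero when $N\ge2$. Bazin \cite{Baz} sharpened the error to $O(n^{-1/2})$ for $N\ge10^8$. Bary-Soroker, Hokken, Kozma and Poonen \cite{BHKP} handled coefficients $\pm1$ along a special sequence of degrees. Very recently, Kogler \cite{Kog} proved the Odlyzko--Poonen conjecture, by an argument specific to $\{0,1\}$.

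Long intervals near the origin can be handled by counting (see \cite[Lemma 3.1]{BKK}). Apart from that case, the theorems just quoted for large $n$, including the conditional ones, require $n$ to be large in terms of the size of the coefficients. We show that no hypothesis on $\CN$ is needed. Throughout the rest of the paper, $c=10^{-5}$.

\begin{thm}\label{thm:sets}
Let $\CN$ be any set of $N\ge2$ integers, let $n\ge1$, and choose $A\in\Upsilon_\CN(n)$ uniformly at random. Then
\[
\P(A\ \text{is reducible})\ll\frac1{N\sqrt n}+\exp(-n^c)\ll\frac1{\sqrt n},
\]
with absolute implied constants.
\end{thm}

The term $1/(N\sqrt n)$ cannot be improved, since it is the order of $\P(A(-1)=0)$ when $\CN=\{1,\dots,N\}$ and $n$ is large. Theorem \ref{thm:sets} is a special case of a result on general measures. We write $\|\mu\|_\infty=\max_a\mu(a)$.

\begin{thm}\label{thm:measures}
There is an absolute constant $C_0$ with the following property. Let $\mu$ be a probability measure on $\Z$ with $\|\mu\|_\infty\le1-\eps<1$, let $n\ge\exp(C_0/\eps)$, and let $a_0,\dots,a_{n-1}$ be independent with law $\mu$. Then, conditionally on $a_0\neq0$,
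\begin{align*}
\P(A\ \text{is reducible})&=\P\big(A(1)A(-1)=0\big)+O\Big(\frac{\|\mu\|_\infty^2}{\eps n}+\exp(-n^c)\Big)\\
&\ll\frac{\|\mu\|_\infty}{\sqrt{\eps n}}+\exp(-n^c),
\end{align*}
with absolute implied constants.
\end{thm}

The passage from irreducibility to the Galois group in \cite{BKK} uses one prime and no bound on the coefficients. Combining it with Theorem \ref{thm:sets} gives the next statement, which covers all intervals, as well as the first $N\ge2$ squares. For the problem of excluding the alternating group, see \cite{BBK}.

\begin{cor}\label{cor:galois}
In Theorem \ref{thm:sets}, suppose that the proportion of even elements of $\CN$ lies in $[0.3,0.7]$. Then the Galois group of $A$ is $\mathcal A_n$ or $\mathcal S_n$ with probability $1-O(n^{-c'})$, where $c'>0$ is absolute.
\end{cor}

\begin{rem}
Here is what we do not prove. We expect irreducibility with high probability as soon as $\eps n\to\infty$, but \S\ref{sec:small} needs $\eps\log n$ to be large. We do not determine the Galois group for every $\CN$. We also cannot remove the term $\exp(-n^c)$ from Theorem \ref{thm:sets}. By rescaling $T$, its removal would give a bound $O_n(1/N)$ when each $a_j$ ranges over its own arbitrary set of $N$ non-zero rationals. Finally, $c$ has not been optimized, and for $\CN=\{0,1\}$ the error term of \cite{Kog} for non-cyclotomic factors is much smaller than ours.
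\end{rem}

\subsection*{Notation}
All constants implied by $O$ and $\ll$ are absolute. The norms $\|r\|_1$ and $\|r\|_2$ of a polynomial are those of its coefficient vector. Integrals over circles are with respect to arc length normalized to have mass $1$. If $F$ is monic, with roots ordered so that $|\beta_1|\ge\cdots\ge|\beta_n|$, we put
\[
M_t(F)=\prod_{i\le t}\max\{1,|\beta_i|\},
\]
so that $M(F)=M_n(F)$ is the Mahler measure. Irreducible polynomials are always monic elements of $\Z[T]$. Such a polynomial is \emph{trivial} if it is $T$ or cyclotomic.

\section{Outline of the proofs}\label{sec:outline}

We work in a slightly more general model. Let $\mu,\eps,n$ be as in Theorem \ref{thm:measures}, let $A_0\in\Z[T]$ be any monic polynomial of degree $n$, and let
\begin{equation}\label{model}
A(T)=A_0(T)+\sum_{j=1}^{n-1}\xi_jT^j,
\end{equation}
where the $\xi_j$ are independent with law $\mu$. We set
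\[
q=\lfloor n^{1/20000}\rfloor,\qquad J=q^{18},\qquad Q=q^{82}.
\]
By taking $C_0$ large, we may assume that $n$ exceeds any given absolute constant and that $\eps\ge1/\log n$.

\subsection{The scale of the measure}
One can sample $\xi_j$ by drawing two independent values from $\mu$ and tossing a fair coin to pick one. Let $\Phi$ be the quantile function of the distance between the two values. It is non-decreasing, and $\Phi\ge1$ on $(1-\eps,1)$. We may therefore write
\[
\xi_j=\xi_j^-+\omega_jd_j,\qquad d_j=\Phi(X_j),
\]
where the pairs $(\xi_j^-,X_j)$ are independent, $X_j$ is uniform on $(0,1)$, and the \emph{coins} $\omega_j\in\{0,1\}$ are fair and independent of everything else. We define
\[
d=\Phi(1-\eps/2)\ge1.
\]
An index $j$ is \emph{light} if $1-\eps<X_j\le1-\eps/2$, so that $1\le d_j\le d$. It is \emph{heavy} if $X_j>1-\eps/2$, so that $d_j\ge d$. We have no upper bound for $d$, so it must cancel exactly from our estimates.

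\subsection{The large roots}
Reduction modulo small primes is of no help, because $\mu$ may be concentrated on one residue class modulo each of them. We study the complex roots instead. Since $A$ is monic, the heavy indices near $n$ force it to have large roots.

\begin{prop}\label{prop:size}
There is an absolute constant $c_0\in(0,1)$ such that, with probability $1-O(e^{-q/2})$, we have $M_{J-1}(A)\ge c_0d\sqrt{\eps J}$.
\end{prop}

They also keep the large roots apart from one another.

\begin{dfn}\label{dfn:sep}
A monic polynomial $F$ of degree $n$ is \emph{$\sigma$-separated} if there are $\rho\in[e^{\sigma/2},e^\sigma]$ and an integer $m\in[n-40q/\sigma,n)$ such that
\[
\zeta(z)=\frac{2F(z)}{d\cdot z^m}
\]
maps each component of $\{z:|z|>\rho,\ |\zeta(z)|<1\}$ conformally onto the unit disc.
\end{dfn}

\begin{prop}\label{prop:sep}
If $\sigma\in\{q^{-18},q^{-83}\}$, then $A$ is $\sigma$-separated with probability $1-O(e^{-q/2})$.
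\end{prop}

We call a monic $F\in\Z[T]$ of degree $n$ \emph{regular} if it satisfies the conclusion of Proposition \ref{prop:size} and is $\sigma$-separated for both values of $\sigma$. In particular, $M_{J-1}(F)\ge d$ for such $F$.

\subsection{Ruling out factors of small height}
A non-trivial irreducible polynomial $G$ has \emph{small height} if $\log M(G)\le(\deg G)/Q$, and \emph{large height} otherwise.

\begin{prop}\label{prop:small}
The probability that $A$ has a factor of small height and degree $\le n/2$ is $O(e^{-q/2})$.
\end{prop}

To prove this, we flip $s$ light coins of low index. Then $A=F+r$, where $F$ has the same law as $A$ and $\|r\|_2\le d\sqrt s$. Suppose that $F$ is regular, and consider all $G$ dividing some such $F+r$. Their roots lie where $|F|$ is not much larger than $d\sqrt s$, and this set has a tiny component around each of the largest roots of $F$. At a cost of $2^J$, we prescribe which of the first $J$ components contain a root of $G$. This gains a factor $M_J(F)$ against $d\sqrt s$. If $s$ is a small multiple of $\eps J$, only $n^{O(1)}$ polynomials $G$ remain, because otherwise two of them would have resultant less than $1$. On the other hand, there are $q^s$ choices of $r$, and $q^s$ is much larger than $2^J$ when $\eps\log n$ is large.

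The inequality behind this is Proposition \ref{prop:gap}. It descends from Fekete's theorem on sets of capacity less than one \cite{Fek}, and is modelled on Mumford's gap principle \cite{Mum}. The regularized energies in its proof are those of Favre and Rivera-Letelier \cite{FRL}.

\subsection{Ruling out factors of large height}

\begin{prop}\label{prop:large}
The probability that $A$ has a factor of large height and degree $\le n/2$ is $O(e^{-q/2})$.
\end{prop}

Now the same inequality has an error term proportional to $\log M(G)$. If a sizeable part of $\log M(G)$ comes from outside the $J$ largest roots, we obtain vectors in $\R^n$ with no small angles between them, and there cannot be many of those. Otherwise we gain a multiple of $(n-2\deg G)\log M(G)$, in the spirit of Runge's method. This leaves degrees close to $n/2$, where the identity $W^2-r^2=(W-r)(W+r)$ shows that large families of factors can occur. We prove in \S\ref{sec:half} that they force $A$ to resemble a square, and that this is unlikely.

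\subsection{A master theorem}
Propositions \ref{prop:small} and \ref{prop:large} together give the following result.

\begin{thm}\label{thm:master}
Let $\mu,\eps,n$ be as in Theorem \ref{thm:measures}. For every monic $A_0\in\Z[T]$ of degree $n$, the probability that the polynomial \eqref{model} has a non-trivial irreducible factor of degree $\le n/2$ is at most $\exp(-n^c)$.
\end{thm}

\section{Deduction of Theorems \ref{thm:sets} and \ref{thm:measures} from Theorem \ref{thm:master}}

\subsection{Proof of Theorem \ref{thm:measures}}
Fix $a_0\ne0$ and apply Theorem \ref{thm:master} with $A_0=T^n+a_0$. It remains to bound the probability $p_m$ that $A$ vanishes at $z=e^{2\pi i/m}$, where $\varphi(m)\le n/2$. We argue as in \cite[Lemma 45]{BV}.

By Kesten's inequality \cite{Kes}, a sum of $t$ independent variables of law $\mu$ takes any given value with probability $\ll\|\mu\|_\infty/\sqrt{\eps t}$. Let $m\le\sqrt n$. The sums $Z_i=\sum_{1\le j<n,\ j\equiv i\,(m)}a_j$, for $1\le i\le m$, are independent and have at least $n/(2m)$ terms each. The numbers $z,\dots,z^{\varphi(m)}$ are linearly independent over $\Q$, so the equation $A(z)=0$ determines $Z_1,\dots,Z_{\varphi(m)}$ from the other $Z_i$. Hence
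\[
p_m\le\big(C\|\mu\|_\infty\sqrt{m/(\eps n)}\,\big)^{\varphi(m)}
\]
with $C$ absolute, and the expression in parentheses is at most $1/2$. Since $\varphi(m)\ge\sqrt{m/2}$, and $\varphi(m)\ge2$ for $m\ge3$, we get
\[
p_1+p_2\ll\frac{\|\mu\|_\infty}{\sqrt{\eps n}},\qquad\sum_{3\le m\le\sqrt n}p_m\ll\frac{\|\mu\|_\infty^2}{\eps n}.
\]
For $m>\sqrt n$, the coefficients $a_1,\dots,a_{\varphi(m)}$ are determined by the others, so $p_m\le e^{-\eps\varphi(m)}$. These $m$ contribute $O(\exp(-n^{1/5}))$. \qed

\subsection{Proof of Theorem \ref{thm:sets} and Corollary \ref{cor:galois}}
Both are trivial for bounded $n$. For large $n$, Theorem \ref{thm:sets} is Theorem \ref{thm:measures} with $\mu$ uniform on $\CN$ and $\eps=1/2$.

For the corollary we use \cite[Propositions 2.3 and 2.4]{BKK} with the single prime $2$. They show that if $n$ is large and $1+|\sum_a(-1)^a\mu(a)|\le(1-n^{-1/10})\sqrt2$, then the probability that $A$ is irreducible with Galois group other than $\mathcal A_n$ and $\mathcal S_n$ is $O(n^{-c'})$. In our case the left-hand side is at most $1.4$, and conditioning on $a_0\neq0$ costs at most a factor $2$. \qed

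\part{The large roots}

\section{Chains of coefficients}

An \emph{$\ell$-chain of length $h$} is a sequence of indices $j_1>\cdots>j_h$ with $j_i-j_{i+1}\ge\ell$ and $d_{j_1}\ge\cdots\ge d_{j_h}\ge1$. Given a chain, we write $\lambda_i(z)=d_{j_i}|z|^{j_i}$. Chains will always be selected as functions of the $X_j$ alone.

\begin{lem}\label{lem:chain}
\textup{(a)} Let $I\subset(0,1)$ be an interval of length $\ge q^{-7}$ on which $\Phi\ge1$, and let $h\ge q$ and $\ell\ge h^2q^8$ be integers. With probability $\ge1-e^{-q}$, a given set of $2h\ell$ consecutive indices contains an $\ell$-chain of length $h$ with all $X_{j_i}\in I$.

\textup{(b)} Fix an $\ell$-chain of length $h$, and let $y,z\in\CC$ with $|z|^\ell\ge100$. Then at most one of the $2^h$ values of its coins gives $|y+\sum_i\omega_{j_i}d_{j_i}z^{j_i}|\le\lambda_h(z)/3$.
\end{lem}

\begin{proof}
(a) Cut the indices into $2h$ blocks of length $\ell$, and cut $I$ into $h$ equal pieces, both in increasing order. The probability that no index $j$ of block $2i$ has $X_j$ in piece $i$ is at most $\exp(-\ell q^{-7}/h)\le e^{-hq}$. Now sum over $i$.

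(b) We have $\lambda_{i+1}(z)\le\lambda_i(z)/100$. Considering the first coin at which two choices differ, we see that their sums differ by at least $\frac{98}{99}\lambda_h(z)$.
\end{proof}

\section{The size of the large roots}

In this section we prove Proposition \ref{prop:size}. We use two standard facts about fair coins.
\begin{itemize}
\item If $c_1,\dots,c_L\in\CC$ have modulus $\ge1$, then $\sum\omega_jc_j$ lies in a given disc of radius $R$ with probability $\ll(1+R)/\sqrt L$. This follows from \cite{Erd} by projecting to one of the axes.
\item If $Z$ is a real function of the coins, $\Delta_jZ$ is its change on flipping coin $j$, and $\sum_j(\Delta_jZ)^2\le v$ everywhere, then $\P(Z>\E Z+t)\le e^{-t^2/v}$ for $t>0$ \cite[Theorem 5.3]{BLM}.
\end{itemize}

\emph{Step 1: a crude bound.} The coefficient of $T^{n-j}$ in $A$ is at most $n^jM_j(A)$ in modulus. If $d_{n-j}\ge x$, then this coefficient has modulus $\ge x/2$ for at least one value of its coin. So, whenever $\P(d_j\ge x)\ge\eps/4$, we have
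\begin{equation}\label{crude}
M_{q^2}(A)\ge xn^{-q^2}/2
\end{equation}
with probability $\ge1-(1-\eps/8)^{q^2}\ge1-e^{-q}$. This applies to $x=d$. If it applies to $x=2^{q^3}d$, we are done. Otherwise $\P(d\le d_j<2^{q^3}d)\ge\eps/4$, so there is an integer $0\le i<q^3$ such that $d'=2^id$ satisfies
\[
p:=\P(d'\le d_j<2d')\ge\frac{\eps}{8(i+1)^2}.
\]
Note that $p\ge q^{-7}$ and $pd'^2\ge\eps d^2/8$.

\emph{Step 2: Jensen integrals.} With $\beta_t$ the roots of $A$, let
\[
\mathfrak m(\sigma)=\sum_{t}\log^+(|\beta_t|e^{-\sigma})=\int_{|z|=e^\sigma}\log|A(z)z^{-n}|.
\]
We claim that, for each integer $K\in[q^{15},J]$, with probability $1-O(n2^{-q})$,
\begin{equation}\label{jensen}
\mathfrak m(1/K)\ge\log(d\sqrt{\eps K})-O(1).
\end{equation}

Let $L$ be the number of $j\in[n-K,n)$ with $d'\le d_j<2d'$. With probability $1-O(e^{-q})$ we have $L\ge pK/2\ge q^8/2$, and $[n-10qK,n)$ contains a $5K$-chain of length $q$ with all $d_{j_i}\ge d'$. Fix values of the $(\xi_j^-,X_j)$ for which this happens. On the circle $|z|=e^{1/K}$, put
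\[
f(z)=\frac{A(z)z^{-n}}{d'\sqrt L}.
\]
It suffices to show that $\int\log^+(1/|f|)\ll1$. Write $v(\tau)$ for the measure of the set where $|f|<\tau$.

Let $1/q\le\tau\le1$. Fix a smooth $\chi:\CC\to[0,1]$ with $\chi(y)=1$ for $|y|\le1$ and $\chi(y)=0$ for $|y|\ge2$. Consider $Z=\int\chi(f/\tau)\ge v(\tau)$ as a function of the $L$ coins above, the other coins being fixed. The first fact gives $\E Z\ll\tau+L^{-1/2}\ll\tau$. Flipping coin $j$ changes $f$ by $\pm c_j(z/|z|)^{j-n}$, where $c_j\asymp L^{-1/2}$. By Taylor's formula,
\[
|\Delta_jZ|\ll\frac{|\hat g(n-j)|}{\tau\sqrt L}+\frac1{\tau^2L},
\]
where $\hat g$ denotes the Fourier coefficients of the bounded function $g=(\partial\chi)(f/\tau)$. Bessel's inequality gives $\sum_j(\Delta_jZ)^2\ll1/(\tau^4L)$. Since $\tau^6L\ge q^2/2$, the second fact shows that $Z\le\E Z+\tau$ with probability $\ge1-e^{-2q}$. Letting $\tau$ run over powers of $2$, we obtain, with probability $1-O(e^{-q})$,
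\begin{equation}\label{vtau}
v(\tau)\ll\tau\qquad(1/q\le\tau\le1).
\end{equation}

Next, let $\tau_0=e^{-11q}$. Our chain has $\lambda_q(z)|z|^{-n}\ge d'e^{-10q}$, so Lemma \ref{lem:chain}(b) gives $\P(|f(z)|<\tau_0)\le2^{-q}$ for each $z$. Hence $v(\tau_0)\le1/n$ with probability $\ge1-n2^{-q}$. In that case $\{|f|<\tau_0\}$ is a union of arcs with $|f|=\tau_0$ at their endpoints. Comparing a point $z$ of such an arc, of length $l$, with an endpoint, we find that
\[
\log\frac{\tau_0}{|f(z)|}\le\sum_t\log\Big(1+\frac{l}{|z-\beta_t|}\Big).
\]
The integral of this over the arc is $O(nl)$. Thus $\int\log^+(\tau_0/|f|)\ll nv(\tau_0)\le1$. Together with \eqref{vtau}, this yields
\[
\int\log^+\frac1{|f|}\le\int_{1/q}^1v(\tau)\frac{\mathrm d\tau}{\tau}+11q\cdot v(1/q)+O(1)\ll1,
\]
and \eqref{jensen} follows.

\emph{Step 3: conclusion.} With probability $1-O(e^{-q/2})$ we have \eqref{crude} for $x=d$ and \eqref{jensen} for all $K$. Let $\sigma=\log^+|\beta_J|$. If $\sigma\ge q^{-15}$, then
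\[
\log M_{J-1}(A)\ge\log M_{q^2}(A)+q^3/2\ge\log(nd).
\]
Otherwise, take $K=\lfloor\min\{J,1/\sigma\}\rfloor$. As $\mathfrak m$ is non-increasing,
\[
\log M_{J-1}(A)=(J-1)\sigma+\mathfrak m(\sigma)\ge(J-1)\sigma+\log(d\sqrt{\eps K})-O(1).
\]
This suffices if $K=J$. It also suffices if $K<J$, because then $(J-1)\sigma\ge J/(4K)\ge\frac12\log(J/K)$. \qed

\section{The separation of the large roots}

Here we prove Proposition \ref{prop:sep}. Let $\ell=10/\sigma$. With probability $\ge1-e^{-q}$, the interval $[n-40q/\sigma,n)$ contains an $\ell$-chain of $2q$ heavy indices. Condition on everything except its coins, and let $F_i$ be the polynomial obtained from $A$ by setting $\omega_{j_{i+1}},\dots,\omega_{j_{2q}}$ to zero. Thus $F_{2q}=A$. For $|z|\ge e^{\sigma/2}$ we have $|z|^\ell\ge100$, and so $\lambda_{i+1}(z)\le\lambda_i(z)/100$.

\emph{Step 1: a circle on which $F_q$ is large.} By Lemma \ref{lem:chain}(b) and Markov's inequality, with probability $\ge1-n^62^{-q}$ the set
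\[
\{z:e^{\sigma/2}\le|z|\le e^\sigma,\ |F_q(z)|\le\lambda_q(z)/3\}
\]
has area $\le n^{-6}$. Fix such an $F_q$. Choose $\rho\in[e^{\sigma/2},e^\sigma]$ at distance $\ge n^{-2}$ from both endpoints and from the modulus of every root of $F_q$. Within distance $n^{-3}$ of the circle $|z|=\rho$, the logarithmic derivative of $F_q(z)/z^{j_q}$ has modulus at most $1.1n^3$. If we had $|F_q|\le\lambda_q/10$ at a point of the circle, the above set would therefore contain a disc of radius $n^{-3}$, which is impossible. So
\begin{equation}\label{circle}
|F_q(z)|>10\lambda_{q+1}(z)\qquad(|z|=\rho).
\end{equation}

\emph{Step 2: removing the critical points.} For $q<i\le2q$, consider $\psi_i(z)=F_{i-1}(z)/(d_{j_i}z^{j_i})$ on $|z|>\rho$, and the following subsets of that region:
\[
\Omega_i=\{|\psi_i|<2\}=\{|F_{i-1}|<2\lambda_i\},\qquad
\Omega_i'=\{|\psi_i+\omega_{j_i}|<\tfrac12\}=\{|F_i|<\lambda_i/2\}.
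\]
Then $\Omega_{i+1}\subset\Omega_i'\subset\Omega_i$. By \eqref{circle} and Rouch\'e's theorem, $\psi_i$ maps each of $\Omega_i,\Omega_i'$ properly to a disc. The degree is the number $N_0$ of roots of $F_q$ in $|z|>\rho$, independently of $i$. Let $Z_i$ and $Z_i'$ count the critical points of $\psi_i$ in $\Omega_i$ and $\Omega_i'$, with multiplicity. By the Riemann--Hurwitz formula, these two sets have Euler characteristics $N_0-Z_i$ and $N_0-Z'_i$.

We claim that $Z_{i+1}\le Z_i'$. The rational function $\psi_i$ has no poles other than $0$ and $\infty$. By the maximum principle, each component of the complement of $\Omega_i$ or $\Omega_i'$ in the Riemann sphere contains $0$ or $\infty$. So the Euler characteristic of such a set is its number of components, minus $1$ if it separates $0$ from $\infty$. If $\Omega_{i+1}$ separates these points, then so does the larger set $\Omega_i'$. Moreover, each component of $\Omega_i'$ contains a zero of $F_i$, and hence a component of $\Omega_{i+1}$. The Euler characteristic of $\Omega_{i+1}$ is thus at least that of $\Omega_i'$, which proves the claim.

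The function $\psi_i$ does not depend on $\omega_{j_i}$, and the two values of this coin give disjoint subsets $\Omega_i'$ of $\Omega_i$. So the expectation of $Z_i'$, given the earlier coins, is at most $Z_i/2$. As $Z_{q+1}\le n$, we get $\E Z_{2q}'\le n2^{-q}$.

If $Z'_{2q}=0$ and $m=j_{2q}$, then $A(z)/z^m$ is an unbranched covering from $\Omega_{2q}'$ to the disc of radius $d_m/2\ge d/2$ about $0$. Hence $A$ is $\sigma$-separated. \qed

\part{Irreducibility}

\section{A gap principle}\label{sec:gap}

Throughout this section $F$ is regular, and
\[
(\sigma,w)=(q^{-18},q^{20})\quad\text{or}\quad(\sigma,w)=(q^{-83},q^{1100}).
\]
We take $\rho,m,\zeta$ from Definition \ref{dfn:sep}. In both cases $n-m\le w/2$ and $\rho^{w/2}\ge n^3$. The perturbations we allow form the set
\[
\CR=\{r\in\Z[T]:\deg r\le w,\ \|r\|_1\le nd\}.
\]

\subsection{Perturbing the outer roots}
We call $\beta_1,\dots,\beta_J$ the \emph{top} roots of $F$, and we call a root \emph{outer} if its modulus exceeds $\rho$. Each component in Definition \ref{dfn:sep} contains exactly one root $\beta$, which is outer and simple. Denote the component by $U_\beta$, and set
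\[
\tau_\beta=n^2|\beta|^{w-m}\le|\beta|^{2w-n}/n,\qquad V_\beta=\{z\in U_\beta:|\zeta(z)|<\tau_\beta\}.
\]

\begin{lem}\label{lem:perturb}
\textup{(a)} If $z\in U_\beta$, $|\zeta(z)|\le1/n$ and $y\notin U_\beta$, then $|z-\beta|\le5|\zeta(z)||y-\beta|$. In particular, $|z-\beta|\le|\beta|^{2w-n}|y-\beta|$ for $z\in V_\beta$.

\textup{(b)} If $|z|>\rho$ and $|F(z)|\le10nd|z|^w$, then $z$ lies in some $V_\beta$.

\textup{(c)} If $r\in\CR$, then $F+r$ has exactly one root in each $V_\beta$, and no other root in $|z|>\rho$.
\end{lem}

\begin{proof}
Part (a) follows from Koebe's one-quarter and growth theorems, applied to the inverse of $\zeta$. In (b), we have $|\zeta(z)|\le20n|z|^{w-m}\le1/n$, so $z$ lies in some $U_\beta$. By (a) with $y=0$, we have $|z/\beta-1|\le5/n$. Hence $|\zeta(z)|\ll n|\beta|^{w-m}$, and $z\in V_\beta$. By (b), $|F|>|r|$ on the boundary of $V_\beta$, so (c) follows from (b) and Rouch\'e's theorem.
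\end{proof}

For a monic divisor $G\in\CC[T]$ of $F+r$, let $S(G)$ be the set of outer roots $\beta$ such that $G$ has a root $\alpha\in V_\beta$. For such a pair, $|\log|\alpha/\beta||\le\sigma/4$ and $\log|\beta|\ge\sigma/2$. Consequently,
\begin{equation}\label{SG}
\Big|\log M(G)-\sum_{\beta\in S(G)}\log|\beta|\Big|\le\sigma\deg G,\qquad\sum_{\beta\in S(G)}\log|\beta|\le2\log M(G).
\end{equation}

\subsection{Energy}
All measures below are real linear combinations of compactly supported positive measures with locally Lipschitz logarithmic potentials. We write
\[
I(\nu,\nu')=\iint\log|z-y|\,\mathrm d\nu(z)\,\mathrm d\nu'(y),\qquad[\chi,\chi']=\frac1{2\pi}\int_\CC\nabla\chi\cdot\nabla\chi'.
\]
Let $\Lambda$ have total mass $0$ and potential $p(z)=\int\log|z-y|\,\mathrm d\Lambda(y)$. Green's formula gives $\int\chi\,\mathrm d\Lambda=-[\chi,p]$ for every real Lipschitz function $\chi$ on the Riemann sphere. In particular, $-I(\Lambda,\Lambda)=[p,p]$. If $\chi_1,\chi_2,\dots$ are non-constant and mutually orthogonal, Bessel's inequality therefore gives
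\begin{equation}\label{bessel}
-I(\Lambda,\Lambda)\ge\sum_a\frac{(\int\chi_a\,\mathrm d\Lambda)^2}{[\chi_a,\chi_a]}.
\end{equation}

For an irreducible $G$ and $\eta>0$, let $\gamma_G$ be the sum of the uniform probability measures on the circles of radius $\eta$ about the roots of $G$. The logarithm of the modulus is subharmonic, and the relevant resultants and discriminants are non-zero integers. Hence, for irreducible $G\ne G'$,
\begin{equation}\label{integrality}
I(\gamma_G,\gamma_{G'})\ge0,\qquad I(\gamma_G,\gamma_G)\ge(\deg G)\log\eta.
\end{equation}

\subsection{The main inequality}
Put $\Gamma=\log(M_J(F)/d)\ge0$.

\begin{prop}\label{prop:gap}
Let $k\le n/2$, $Y>0$ and $B\in[d,nd]$. Let $G_1,\dots,G_N$ be distinct irreducible polynomials of degree $k$ with $\log M(G_i)\le Y$. Assume that $G_i\mid F+r_i$, where $r_i\in\CR$ and
\begin{equation}\label{excess}
\sum_{G_i(\alpha)=0}\log^+\frac{|r_i(\alpha)|}{B\max\{1,|\alpha|\}^w}\le k.
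\end{equation}
Assume also that the set $S_0$ of top roots in $S(G_i)$ is the same for all $i$, and let $Y_0=\sum_{\beta\in S_0}\log|\beta|$. Then there are a symmetric matrix $(K_{ij})$ and vectors $x_i\in\R^n$ such that:
\begin{enumerate}
\item the matrix $(K_{ij}-\langle x_i,x_j\rangle)$ is positive semi-definite;
\item $\frac n{10}\sum_{\beta\in S(G_i)\setminus S_0}\log|\beta|\le\|x_i\|^2\le n^3(Y+1)$;
\item for all $i$ and $j$,
\[
K_{ij}\le-\frac{k^2}n\Big(\Gamma-\log\frac Bd\Big)-\frac{(n-2k)Y_0}2+O\Big(\frac{k(k+wJY)}n+1_{i=j}\,n^2(\Gamma+Y+n)\Big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: discarding the very large roots.} Among the numbers $e^{Y+1}n^t$ with $t=0,\dots,J$, there is one, say $R$, such that no top root has modulus in $(R,nR]$. Let $\Pi$ be the product of the moduli of the top roots beyond $nR$, and let $P$ be $F$ with the corresponding linear factors removed. Its degree is $n'\ge n-J$, and
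\begin{equation}\label{FP}
\tfrac12|F(z)|\le\Pi|P(z)|\le2|F(z)|\qquad(|z|\le2R).
\end{equation}
Set $b=B/\Pi$ and
\[
u(z)=\max\{\log|P(z)|,\ \log b+w\log^+|z|\}.
\]
This function is subharmonic and locally Lipschitz, and it equals $\log|P|$ near infinity. It is therefore the potential of a positive measure $\nu$ of mass $n'$. As $u\ge\log b$, we have $I(\nu,\nu)\ge n'\log b$.

\emph{Step 2: an upper bound for the energies.} Define $\eta$ by $1/\eta=n(3R)^nM(F)/d$. Since $M_{J-1}(F)\ge d$, we have $\log^+|\beta_J|\le\Gamma$. Hence $M(F)/d\le e^{n\Gamma}$, and
\begin{equation}\label{eta}
\log(1/\eta)\ll n(\Gamma+Y+n).
\end{equation}
By \eqref{FP} and Cauchy's estimate, $|P'|\le2(3R)^nM(F)/\Pi\le b/\eta$ on $|z|\le R$. So, if $G_i(\alpha)=0$ and $|z-\alpha|\le\eta$, then
\begin{equation}\label{nearroot}
|P(z)|\le|P(\alpha)|+b\le(2|r_i(\alpha)|+B)/\Pi.
\end{equation}
With \eqref{excess}, this gives $\int u\,\mathrm d\gamma_{G_i}\le k\log b+wY+3k$. Let $\kappa=k/n'$ and $\Lambda_i=\gamma_{G_i}-\kappa\nu$, a measure of mass $0$. Expanding, and using \eqref{integrality} and $\kappa^2n'=\kappa k$, we obtain
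\begin{equation}\label{upper}
-I(\Lambda_i,\Lambda_j)\le\kappa k\log b+2\kappa wY+6\kappa k+1_{i=j}\,k\log(1/\eta).
\end{equation}

\emph{Step 3: the contribution of the outer roots.} Let $\CB$ be the set of outer roots of modulus $\le R$. It contains every $S(G_i)$. For $\beta\in\CB$, consider the ring
\[
\{z\in U_\beta:\tau_\beta\le|\zeta(z)|\le1/n\}.
\]
By Lemma \ref{lem:perturb}(a,b) and \eqref{FP}, we have $|P(z)|>5nd|z|^w/\Pi$ on it. So $u=\log|P|$ near the ring, and $\nu$ gives mass $0$ to the ring and mass $1$ to $V_\beta$. The right-hand side of \eqref{nearroot} is at most $4nd\max\{1,|z|\}^w/\Pi$, so the discs $|z-\alpha|\le\eta$ do not meet the ring. Therefore $\Lambda_i$ vanishes on the ring, and $\Lambda_i(V_\beta)=1_{\beta\in S(G_i)}-\kappa$.

Let $\chi_\beta=\log^+\big(1/(n\max\{|\zeta|,\tau_\beta\})\big)$ on $U_\beta$, and $\chi_\beta=0$ elsewhere. These functions have disjoint supports. By conformal invariance, $[\chi_\beta,\chi_\beta]$ equals
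\[
m_\beta:=\log\frac1{n\tau_\beta}\in\big[(n-2w)\log|\beta|,\ n\log|\beta|\big],
\]
and $\int\chi_\beta\,\mathrm d\Lambda_i=m_\beta(1_{\beta\in S(G_i)}-\kappa)$. Write $\CB_0$ for the set of top roots in $\CB$, and define
\[
K_{ij}=-I(\Lambda_i,\Lambda_j)-\sum_{\beta\in\CB_0}m_\beta(1_{\beta\in S_0}-\kappa)^2,\qquad
x_i=\big(\sqrt{m_\beta}\,(1_{\beta\in S(G_i)}-\kappa)\big)_{\beta\in\CB\setminus\CB_0}.
\]
Part (a) is \eqref{bessel} applied to the linear combinations of the $\Lambda_i$. Part (b) follows from $\kappa\le0.6$ and $\log R\le Y+1+J\log n$.

\emph{Step 4: proof of \textup{(c)}.} The sum subtracted in $K_{ij}$ equals
\[
\kappa^2\sum_{\beta\in\CB_0}m_\beta+(1-2\kappa)\sum_{\beta\in S_0}m_\beta.
\]
Let $L=\sum_{\beta\in\CB_0}\log|\beta|\le J\log R$. A top root is counted in $\Pi$, or belongs to $\CB_0$, or has modulus $\le e^\sigma$. Since $J\sigma\le1$, we get $L\ge\log(M_J(F)/\Pi)-1$. Hence
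\[
\kappa^2\sum_{\beta\in\CB_0}m_\beta\ge\kappa kL-2\kappa^2wL\ge\kappa k\Big(\log b+\Gamma-\log\frac Bd\Big)-O\big(\kappa(k+wJY)\big),
\]
where we used $wJ^2\log n\le n$. The term $\kappa k\log b$ cancels the one in \eqref{upper}. Next, $1-2\kappa\ge(n-2k)/n'-J/n'$, so
\[
(1-2\kappa)\sum_{\beta\in S_0}m_\beta\ge\tfrac34(n-2k)Y_0-2JY_0\ge\tfrac12(n-2k)Y_0-1_{k>n/4}\cdot2JY_0.
\]
The last term is $O(kJY/n)$ by \eqref{SG}. We conclude by \eqref{eta} and \eqref{upper}, noting that $k/n\le\kappa\le(1+2J/n)k/n$ and $0\le\log(B/d)\le\log n$.
\end{proof}

\section{Ruling out factors of small height}\label{sec:small}

In this section $(\sigma,w)=(q^{-18},q^{20})$. By Dobrowolski's theorem \cite{Dob}, a non-trivial irreducible $G$ of degree $\le n$ has $\log M(G)\gg(\log n)^{-3}$, so $\log M(G)\ge1/q$. If $G$ has small height, its degree is therefore at least $q^{81}$. Its roots are then well distributed around the unit circle. We need this in the following form, which we prove by the method of \cite{FRL}.

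\begin{lem}\label{lem:equi}
If $G$ has small height and degree $k\le n$, and $\deg r\le w$, then
\[
\sum_{G(\alpha)=0}\frac{|r(\alpha)|^2}{\max\{1,|\alpha|\}^{2w}}\le2k\|r\|_2^2.
\]
\end{lem}

\begin{proof}
Assume that $\|r\|_2=1$, and let $\chi(z)=|r(z)|^2/\max\{1,|z|\}^{2w}$. This function has mean $1$ on the unit circle. Using the coordinates $z$ and $1/z$, we see that its Lipschitz constant on the sphere is $O(w^2)$, so $[\chi,\chi]\ll w^4$. Take $\eta=1/k$, and let $\Lambda$ be $\gamma_G$ minus $k$ times the uniform measure on the unit circle. By \eqref{integrality},
\[
-I(\Lambda,\Lambda)\le k\log k+2k(\log M(G)+1)\ll k^2q^{-81}\log n.
\]
Since $w^2=q^{40}$, inequality \eqref{bessel} gives
\[
\sum_{G(\alpha)=0}\chi(\alpha)=\int\chi\,\mathrm d\gamma_G+O(w^2)=k+O\big(k\sqrt{(\log n)/q}\,\big)\le2k.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:countsmall}
There is an absolute constant $c_1\in(0,1)$ such that the following holds with $s=\lfloor c_1\eps J\rfloor$. If $F$ is regular, then at most $n^62^J$ polynomials of small height and degree $\le n/2$ divide some $F+r$ with $r\in\CR$ and $\|r\|_2\le d\sqrt s$.
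\end{lem}

\begin{proof}
Fix the degree $k$ and the set $S_0$, in at most $n2^J$ ways, and suppose that $N$ polynomials remain. Apply Proposition \ref{prop:gap} with $Y=k/Q$ and $B=d\sqrt s$. Condition \eqref{excess} follows from Lemma \ref{lem:equi}, since $\log^+x\le x^2/2$. We have $wJY\le k$, and $\sum_{i,j}K_{ij}\ge0$ by part (a). So part (c) gives
\[
N\cdot\frac{k^2}n\big(\Gamma-\tfrac12\log s-C_1\big)\le C_1n^2(\Gamma+n)
\]
with an absolute constant $C_1\ge1$. As $\Gamma\ge\log(c_0\sqrt{\eps J})$, the choice $c_1=c_0^2e^{-2C_1-2}$ makes the expression in parentheses on the left at least $1$. That expression is then $\gg(\Gamma+n)/n$, and so $N\ll n^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
With probability $\ge1-e^{-q}$, there are at least $qJ$ light indices in $[1,w]$. In that case, choose $s$ of them uniformly at random, flip their coins, and call the resulting polynomial $F$. Otherwise let $F=A$. Then $F$ has the same law as $A$, so it is regular with probability $1-O(e^{-q/2})$.

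Condition on the $(\xi_j^-,X_j)$ and on the coins of $F$, assuming that there are enough light indices and that $F$ is regular. The flipped set is still uniformly distributed. So $r=A-F$ is uniform on a set of at least $\binom{qJ}s\ge q^s$ elements of $\CR$, all with $\|r\|_2\le d\sqrt s$. A polynomial of small height has degree $>w$, so it divides $F+r$ for at most one of them. By Lemma \ref{lem:countsmall}, the conditional probability that we must bound is at most $n^62^Jq^{-s}$. Finally, $s\log q\gg J\eps\log n\ge C_0J$. If $C_0$ is large enough, the bound is therefore at most $e^{-J}$.
\end{proof}

\section{Factors of degree close to $n/2$}\label{sec:half}

For the rest of the paper, $(\sigma,w)=(q^{-83},q^{1100})$ and $D=\lfloor n/\sqrt q\rfloor$. When $k$ is close to $n/2$, we replace the resultant of two factors by a determinant built from three.

\begin{lem}\label{lem:syzygy}
Let $F$ be regular. Let $G_1,G_2,G_3$ be distinct irreducible polynomials of degree $k\in[n/2-D,n/2]$, each dividing some $F+r$ with $r\in\CR$. Let $S_0$ be a set of top roots contained in every $S(G_i)$, and let $E_i$ be $G_i$ with its roots in $\bigcup_{\beta\in S_0}V_\beta$ removed. Suppose that
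\[
Y_0:=\sum_{\beta\in S_0}\log|\beta|\ge\sqrt n\qquad\text{and}\qquad\int_{|z|=1}\log\max_i|E_i(z)|\le\frac{Y_0}{q^{2/3}}.
\]
Then $u_1G_1+u_2G_2+u_3G_3=0$ for some $u_i\in\Q[T]$ of degree $<D$, not all zero.
\end{lem}

\begin{proof}
The relations among three coprime polynomials of degree $k$ form a free module with generators of degrees $e_1,e_2$, where $e_1+e_2=k$. The relations of degree $<\ell$ form a space of dimension $\sum_i\max\{\ell-e_i,0\}$ (see \cite{CSC}). If the lemma fails, then $e_1,e_2\ge D$, so $e_1,e_2\le\ell:=k-D$. The polynomials $T^aG_i$ with $0\le a<\ell$ then span a space of dimension $3\ell-(2\ell-k)=k+\ell$. Choose a basis $P_1,\dots,P_{k+\ell}$ among them. They have degree $<k+\ell$, so their coefficient matrix is square, and its determinant is a non-zero integer.

Let $h=\#S_0$ and $t=k+\ell-h\le n-D$. By averaging, there is $y$ with $|y|=1$ such that the set $\mathcal Z$ of solutions to $z^t=y$ satisfies
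\[
\sum_{z\in\mathcal Z}\log\max_i|E_i(z)|\le nY_0/q^{2/3}.
\]
Let $\mathcal D$ be the modulus of the determinant of the values of the $P_a$ on $\mathcal Z\cup S_0$. It is at least the modulus of the Vandermonde determinant of these points. If $\Delta_0$ is the product of $|\beta-\beta'|$ over unordered pairs in $S_0$, we get
\begin{equation}\label{lowerdet}
\mathcal D\ge t^{t/2}\Delta_0\prod_{\beta\in S_0}|\beta^t-y|\ge2^{-J}e^{tY_0}\Delta_0.
\end{equation}

We now bound the entries. For $z\in\mathcal Z$ we have $|P_a(z)|\le3^Je^{Y_0}\max_i|E_i(z)|$. Let $\beta\in S_0$. By Lemma \ref{lem:perturb}(a), the root of $G_i$ in $V_\beta$ is within $|\beta|^{1+2w-n}$ of $\beta$, and its root in $V_{\beta'}$ is within $2|\beta-\beta'|$ of $\beta$ when $\beta'\ne\beta$. Also, $|E_i(\beta)|\le(2|\beta|)^{k-h}M(E_i)$ and $M(E_i)\le e^{Y_0}$. Therefore
\[
|P_a(\beta)|\le2^ke^{Y_0}|\beta|^{t+2w-n}\prod_{\beta'\in S_0\setminus\{\beta\}}|\beta-\beta'|.
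\]
Expanding the determinant gives
\[
\mathcal D\le n!\,\Delta_0^2\exp\big(tY_0+(2w-D)Y_0+nY_0/q^{2/3}+O(nJ+JY_0)\big).
\]
Since $\log\Delta_0\le2J^2Y_0$, comparison with \eqref{lowerdet} shows that
\[
DY_0\ll(w+J^2+n/q^{2/3})Y_0+nJ.
\]
This is false, because $Y_0\ge\sqrt n$.
\end{proof}

We call a monic polynomial $A$ of degree $n$ \emph{exceptional} if
\begin{equation}\label{exceptional}
\deg(\theta A-W^2)\le n/10
\end{equation}
for some $W\in\CC[T]$ and some non-zero Laurent series $\theta=p+\sqrt\Delta\in\CC((1/T))$, where $p,\Delta\in\CC[T]$ have degree $\le n/q^{1/3}$.

\begin{lem}\label{lem:pell}
Let $G_1,\dots,G_4$ be distinct irreducible polynomials of degree $k\in[n/2-D,n/2]$, any three of which satisfy the conclusion of Lemma \ref{lem:syzygy}. Suppose that $G_iH_i=F+r_i$ with distinct $r_i\in\CR$. Then $F+r_1$ is exceptional.
\end{lem}

\begin{proof}
Call a rational function \emph{short} if its numerator and denominator have degree $O(D)$. We perform only a bounded number of operations on such functions. For $i\ne j$, neither $G_i/G_j$ nor $H_i/H_j$ is short, because $G_i,G_j$ are coprime and $\gcd(H_i,H_j)$ divides $r_i-r_j$. In particular, all three coefficients in each of the given relations are non-zero.

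Let $j\in\{3,4\}$. We have $u_1G_1+u_2G_2\equiv0\pmod{G_j}$ with non-zero $u_1,u_2$ of degree $<D$. Multiplying by $H_1H_2$, and using $G_iH_i\equiv r_i-r_j\pmod{G_j}$, we find that $G_j$ divides
\[
u_1(r_1-r_j)H_2+u_2(r_2-r_j)H_1.
\]
This polynomial is non-zero and has degree $\le k+4D$. So $G_3$ and $G_4$ are linear combinations of $H_1$ and $H_2$ with short coefficients. The matrix of these coefficients is invertible, as $G_3/G_4$ is not short. Hence $H_1,H_2$ are short combinations of $G_3,G_4$, and thus of $G_1,G_2$.

Write $G=G_1$ and $H=H_1$. We claim that
\[
a_2G^2+a_1GH+a_0H^2=e
\]
for short polynomials $a_0,a_1,a_2,e$, with the $a_i$ not all zero. This is clear if $H/G$ is short. Otherwise, we can express $G_2$, and then $H_2$, as short combinations of $G$ and $H$, and substitute in $GH-G_2H_2=r_1-r_2\ne0$.

Comparing degrees shows that $a_0,a_2$ are not both zero. From now on we use only that $G$ and $H$ have degree $n/2+O(D)$, so we may assume that $a_2\ne0$. With $\Delta=a_1^2-4a_0a_2$, we have
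\[
(2a_2G+a_1H)^2=\Delta H^2+4a_2e.
\]
If $\Delta=0$, then $2a_2G+a_1H$ is short, so $a_1\ne0$. The identity
\[
(2a_2G-a_1H)^2=-8a_1a_2GH+4a_2e
\]
then gives \eqref{exceptional} for $GH$. If $\Delta\ne0$, then $\Delta$ has a square root in $\CC((1/T))$ such that $2a_2G/H+a_1-\sqrt\Delta$ has degree $\le-n+O(D)$. Multiplying by $2a_2GH$, we see that
\[
(2a_2G)^2-2a_2(\sqrt\Delta-a_1)GH
\]
has degree at most $O(D)$. This is \eqref{exceptional} with $\theta=2a_2(\sqrt\Delta-a_1)$, and $\theta\ne0$ because $a_2G$ is not short.
\end{proof}

\begin{lem}\label{lem:exceptional}
The random polynomial $A$ is exceptional with probability $O(e^{-q})$.
\end{lem}

\begin{proof}
Let $D'=n/q^{1/3}$, and suppose that \eqref{exceptional} holds. Either $\theta=2p$, or $\theta(p-\sqrt\Delta)$ is a non-zero polynomial. In both cases $t=\deg\theta$ satisfies $|t|\le D'$. After scaling, $\theta$ and $W$ have leading coefficient $1$, and $\deg W=(n+t)/2\le0.6n$. Write $\theta=p+\lambda\sqrt{\Delta_1}$, where $\lambda\in\CC$, $\Delta_1$ is monic of even degree, and its square root has leading coefficient $1$. Fix $t$ and $\deg\Delta_1$, in at most $n^2$ ways. Let $v$ be the vector formed by $\lambda$ and the coefficients of $p$ and $\Delta_1$. It has $O(D')$ entries.

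Divide $\theta,A,W$ by their leading terms to get power series $\tilde\theta,\tilde A,\tilde W$ in $z=1/T$. The coefficients of $\tilde\theta$ up to order $n$ are polynomials in $v$ of degree $\le2n$. By \eqref{exceptional}, $\tilde\theta\tilde A$ and $\tilde W^2$ agree up to order $0.8n$. So $\tilde W$ is the truncation of $(\tilde\theta\tilde A)^{1/2}$ at order $\deg W$, and $\tilde A$ agrees with $\tilde W^2/\tilde\theta$ up to order $0.8n$. It follows that, once the coefficients $a_{n-i}$ of $A$ with $i\le0.6n$ are fixed,
\[
a_{n-i}=P_i(v)\qquad(0.6n<i\le0.8n)
\]
for fixed polynomials $P_i$ of degree $\le2n^2$.

With probability $\ge1-e^{-q}$, at least $\eps n/10$ of the indices in this range have $d_{n-i}\neq0$. Condition on everything except their coins, and let $a_{n-i}^-$ be the value of $a_{n-i}$ when its coin is $0$. The coins are determined by which of the polynomials $P_i-a_{n-i}^-$ vanish at $v$. By \cite[Theorem 1.1]{RBG}, a sequence of polynomials in $l$ variables whose degrees have sum $\le\delta$ has at most $\binom{\delta+l}{l}$ zero-patterns. So the conditional probability is at most $n^{O(D')}2^{-\eps n/10}\le e^{-q}$.
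\end{proof}

\section{Ruling out factors of large height}

\begin{lem}\label{lem:countlarge}
Let $F$ be regular. At most $\exp(q^{333})$ polynomials $G$ of large height and degree $\le n/2$ divide some non-exceptional $F+r$ with $r\in\CR$.
\end{lem}

\begin{proof}
Sort these $G$ by their degree $k$, by the set $S_0$ of top roots in $S(G)$, and by the number $Y\in2^{\Z}$ with $Y/2<\log M(G)\le Y$. Since $G$ has large height, $k\le QY$, that is, $\sigma k\le Y/q$. By \eqref{SG}, $S(G)$ is non-empty, and $Y$ is within a factor $4n$ of $\log|\beta|$ for its largest element $\beta$. So there are $O(n\log n)$ possible values of $Y$, and at most $n^32^J$ classes. Fix one of them.

We apply Proposition \ref{prop:gap} to it with $B=nd$, for which \eqref{excess} is trivial. As $1\le k\le QY$ and $q^{2000}\le n^{1/10}$, part (c) gives
\begin{equation}\label{Klarge}
K_{ij}\le-\frac\Gamma n-\frac{(n-2k)Y_0}2+n^{1/10}Y+O\big(1_{i=j}\,n^4(\Gamma+Y)\big).
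\end{equation}
The conclusions of that proposition are inherited by subfamilies. Put $Y_1(G)=\sum_{\beta\in S(G)\setminus S_0}\log|\beta|$. We count the $G$ in each of three cases.

\emph{Case 1: $Y_1(G)>Y/q$.} Here $nY/(10q)\le\|x_i\|^2\le n^4Y$. Suppose that there are more than $n^8$ such $G$. Then $N\ge n^7$ of them satisfy $L\le\|x_i\|\le2L$, for some $L$ with $L^2\ge nY/(10q)$. We use the polynomial method for spherical codes \cite{DGS}. Let
\[
t_{ij}=\frac{\langle x_i,x_j\rangle}{\|x_i\|\|x_j\|},\qquad a=n^{-1/2},\qquad c_{ij}=(t_{ij}+a)^2,\qquad\Sigma=\sum_{i,j}c_{ij}.
\]
The matrix $(t_{ij})$ is positive semi-definite, with trace $N$ and rank $\le n$. So $\sum t_{ij}\ge0$ and $\sum t_{ij}^2\ge a^2N^2$, and Schur's product theorem gives $\sum t_{ij}^3\ge0$. In particular, $\Sigma\ge N^2/n\ge Nn^6$. The identity $(t-\frac a2)(t+a)^2=t^3+\frac32at^2-\frac12a^3$ now shows that
\[
\sum_{i,j}c_{ij}t_{ij}\ge a\Sigma/2.
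\]
On the other hand, the matrix with entries $c_{ij}/(\|x_i\|\|x_j\|)\ge0$ is positive semi-definite. By Proposition \ref{prop:gap}(a) and \eqref{Klarge},
\[
\sum_{i,j}c_{ij}t_{ij}\le\sum_{i,j}\frac{c_{ij}K_{ij}}{\|x_i\|\|x_j\|}\le\frac{\Sigma}{L^2}\Big(n^{1/10}Y-\frac\Gamma{4n}+O\Big(\frac{\Gamma+Y}{n^2}\Big)\Big)\le20qn^{-9/10}\Sigma.
\]
These two bounds contradict each other. So Case 1 accounts for at most $n^8$ polynomials.

In the remaining cases $Y_1(G)\le Y/q$, and so $Y_0\ge Y/3$ by \eqref{SG}.

\emph{Case 2: $Y_1(G)\le Y/q$ and $n-2k\ge n/q$.} Now \eqref{Klarge} gives
\[
K_{ij}\le-(\Gamma+Y)/n+O\big(1_{i=j}\,n^4(\Gamma+Y)\big).
\]
Since $\sum_{i,j}K_{ij}\ge0$, there are $O(n^5)$ such $G$.

\emph{Case 3: $Y_1(G)\le Y/q$ and $n-2k<n/q$.} Here $k\ge n/2-D$ and $Y_0\ge k/(3Q)\ge\sqrt n$. Let $E$ be $G$ with its roots in $\bigcup_{\beta\in S_0}V_\beta$ removed. By \eqref{SG}, $\log M(E)\le2Y/q$. Tile $[-2,2)^2\subset\CC$ by squares of side $\sigma^2=q^{-166}$, and sort the $G$ further by the number of roots of $E$ in each square. This produces $n^{O(q^{332})}$ subclasses. We show that each has at most six members.

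Take three members of a subclass. Match the roots of $E_i$ in $[-2,2)^2$ with roots of $E_1$ in the same squares. Every other root $\alpha$ has $|\alpha|\ge2$, so that $|z-\alpha|\le|\alpha|^2$ when $|z|=1$. Hence, on the unit circle,
\[
\max_i|E_i(z)|\le e^{4Y/q}\prod_{\alpha}\big(|z-\alpha|+2\sigma^2\big),
\]
where $\alpha$ runs over the roots of $E_1$ in $[-2,2)^2$. As $\log(1+x)\le\sqrt x$, the logarithm of each factor has integral at most $\log^+|\alpha|+O(\sigma)$. Consequently,
\[
\int_{|z|=1}\log\max_i|E_i|\le6Y/q+O(\sigma k)\le Y_0/q^{2/3},
\]
and Lemma \ref{lem:syzygy} applies to these three members.

Now attach to each member an $r\in\CR$ such that it divides $F+r$ and $F+r$ is not exceptional. One $r$ serves at most two members, since $k>n/3$. Among seven members we would find four with distinct $r$, contradicting Lemma \ref{lem:pell}.

In total, there are at most $n^32^J\cdot n^{O(q^{332})}\le\exp(q^{333})$ polynomials $G$.
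\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Let $h=q^{334}$ and $\ell=h^2q^8$, so that $2h\ell\le w$. With probability $\ge1-e^{-q}$, there is an $\ell$-chain of $h$ light indices in $[1,w]$. Let $F$ be obtained from $A$ by tossing the coins of this chain afresh, and let $F=A$ if there is no such chain. Then $F$ has the same law as $A$, and $A-F\in\CR$. By Propositions \ref{prop:size} and \ref{prop:sep} and Lemma \ref{lem:exceptional}, with probability $1-O(e^{-q/2})$ the chain exists, $F$ is regular and $A$ is not exceptional. In that event, any factor of $A$ of large height and degree $\le n/2$ belongs to the list given by Lemma \ref{lem:countlarge}, which depends only on $F$.

Condition on the $(\xi_j^-,X_j)$ and on the coins of $F$. The coins of $A$ along the chain remain fair and independent. Each $G$ in the list has a root $\alpha$ with $\log|\alpha|>1/Q$, so that $|\alpha|^\ell\ge100$. By Lemma \ref{lem:chain}(b), $G$ divides $A$ with conditional probability at most $2^{-h}$. Summing over the list gives $\exp(q^{333})2^{-h}\le e^{-q}$. This proves the proposition, and with it Theorem \ref{thm:master}.
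\end{proof}

\end{document}
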